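\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\p}{\mathfrak p}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\s}{\mathbf s}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\Sel}{{\rm Sel}}
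\newcommand{\Ha}{{\rm Ha}}

\begin{document}

\title{Specialization theorem and tame Maillot--R\"ossler formula for arbitrary motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} V.~Maillot and D.~R\"ossler conjectured that the arithmetic Chern character of a motive is a Chern class of its Hodge bundles multiplied by a logarithmic derivative of an Artin $L$-function. We formulate a counterpart of this conjecture modulo a prime, and prove it for smooth families over a projective base of positive dimension. The theorem holds for each cohomology group separately, for its direct factors, and for arbitrary coefficient fields. Its proof rests on a specialization theorem for Chern--Simons classes of crystalline local systems. We also show that Chern numbers of Hodge bundles annihilate the even $K$-groups of the field of definition, away from explicit primes.

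\tableofcontents

\section{Introduction}
The fixed point formula of K.~K\"ohler and D.~R\"ossler \cite{KR}, extended to families by S.~Tang \cite{Ta}, is the main source of evidence for a conjecture of V.~Maillot and D.~R\"ossler \cite{MR1,MR2}. We begin by recalling its shape. Let $H$ be the de Rham bundle of a motive with coefficients in a Galois number field, and let $H_\sigma$ be its eigenbundles. For an irreducible Artin character $\chi$ with $L(\chi,1-n)\neq0$, one expects
\[
\sum_\sigma\chi(\sigma)\,\widehat{\rm ch}_n(\overline H_\sigma)
=-\Big(2\frac{L'}{L}(\chi,1-n)+\sum_{j=1}^{n-1}\frac1j\Big)
\sum_{\sigma,i}\chi(\sigma)\,i\,{\rm ch}_{n-1}(\gr^iH_\sigma).
\]
For $n=1$ this contains forms of the conjectures of Gross--Deligne and of Colmez. A fixed point formula computes an alternating sum of cohomology groups, and its eigenvalues are roots of unity. The cases proved in \cite{MR2} therefore concern Dirichlet characters, and either alternating sums or abelian schemes. For a single cohomology group of a general variety the problem is open even when $n=1$ (cf. \cite{Fr,KO}).

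In this paper we replace the archimedean place by a prime $p$, and remove both restrictions. Let $\ell$ be a prime factor of $p-1$, let $m$ be the $\ell$-part of $p-1$, and put $\Lambda=\Z/m\Z$. The real logarithm is replaced by a discrete logarithm $\log:\F_p^\times\to\Lambda$. The complex conjugate of the Hodge filtration is replaced by the conjugate filtration in characteristic $p$. The function $L(\rho,s)$ near $s=1-n$ is replaced by an element $\theta_\rho(T)$ of a group ring, which interpolates the values at $1-n$ of the twists of $\rho$ by characters modulo $p$.

Consider a motive with coefficients in $E$ over a smooth projective variety $S$ of dimension $n-1\geq1$, defined over a Galois number field $k\supset E$. Fix a prime $\lambda$ of $E$ above $p$. For each prime $\p$ of $k$ above $p$, the $\lambda$-part $H_{\lambda,\p}$ of $H$ modulo $\p$ has two invariants. The first is the Chern number
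\[
h_\lambda(\p)=\int_{S_\p}\sum_i i\,s_{n-1}(\gr^iH_{\lambda,\p}),\qquad s_j=j!\,{\rm ch}_j .
\]
The second is a secondary invariant $\cs_\lambda(\p)\in\Lambda$, which we construct from the two filtrations and the Cartier isomorphism. Our main result, Theorem~\ref{main}, says that for all $\ell$ outside an explicit finite set and all good $p\equiv1\pmod\ell$,
\[
\cs_\lambda=n\,\cL(h_\lambda).
\]
Here $\cL$ is a ${\rm Gal}(k/\Q)$-equivariant operator which does not depend on the motive or on $S$. Its determinant on the multiplicity space of an Artin representation $\rho$ is a leading coefficient of $\theta_\rho(T)/L(\rho,1-n)$, divided by an explicit Euler factor. For example, for any smooth projective $X\to S$, any degree $w$ and even $n$, we obtain
\[
\int_{S_\p}\cs_n\big(H^w_{\rm dR}\big)
=\frac{n}{B_n}\sum_{a=1}^{p-1}B_n(a)\log a\ \cdot\int_S\sum_i i\,s_{n-1}\big(R^{w-i}f_*\Omega^i_{X/S}\big).
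\]
When $S$ is a curve, the constant is $-16\log\prod_{a\leq(p-1)/2}a^a$. Thus the number found by L.~Merel \cite{Me} in the theory of the Eisenstein ideal governs every smooth projective family over a projective curve.

The same method gives a Stickelberger theorem, Theorem~\ref{stick}: the Chern numbers of the Hodge bundles form an annihilator of $K_{2n-2}(\cO_k)\otimes\Z_\ell$, for every odd prime $\ell\nmid n$ of good reduction. This extends to families of arbitrary weight the fact that the type of a Hecke character annihilates the class group. For $k=\Q$ it says that the irregular primes dividing $B_n/n$ divide these Chern numbers, subject to good reduction. For abelian schemes over $\Q$ that divisibility is due to T.~Feng, S.~Galatius and A.~Venkatesh \cite{FGV}, who need no hypothesis on the reduction.

The proof has a local and a global part. Quillen's class in $H^{2n-1}(\GL_r(\F_p),\Lambda)$ (cf. \cite{Qu}) can be evaluated on the \'etale realization modulo $\lambda$. Our specialization theorem shows that at $\p$ this class has residue $n\,h_\lambda(\p)$ and unramified part $\cs_\lambda(\p)$. Its integral over $S$ is a class in $H^1(k,\Lambda(1-n))$, and global duality shows that such a class is determined by its residues. No Euler characteristic is taken, which is why the degrees stay separate.

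Several ideas come from earlier work. Chern--Simons invariants of \'etale local systems were studied by M.~Kim \cite{Ki} and G.~Pappas \cite{Pa}. A relation between odd classes of $\Q_p$-local systems and Chern classes of Hodge bundles, parallel to our residue formula, has been announced by L.~Pan and A.~Petrov. The degeneration in Section~5 comes from the theory of $F$-gauges \cite{Bh}. The link between tame $\cL$-invariants and derivatives of Stickelberger elements goes back to B.~Gross \cite{Gr} at $s=0$; for the Riemann zeta function at negative integers see E.~Lecouturier \cite{Le} and P.~Wake \cite{Wa}. We deduce the version that we need from a theorem of H.~Johnston and A.~Nickel \cite{JN}. We stress that the archimedean conjecture is not proved here.

Section~2 recalls the realizations of a motive. Section~3 constructs the secondary class, and Section~4 contains the Galois cohomology. The specialization theorem is proved in Section~5 and the main results in Section~6.

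\section{Motives and their realizations}
Let $k/\Q$ be a finite Galois extension with group $G$, and let $E$ be a subfield of $k$. Let $S$ be a connected smooth projective $k$-scheme of dimension $n-1\geq1$, and let $f:X\to S$ be smooth and projective.

\begin{defn}
A motive over $S$ with coefficients in $E$ is given by an integer $w\geq 0$ and a $\Q$-algebra homomorphism, not necessarily unital, from $E$ to the endomorphisms of $R^wf_*$ induced by relative algebraic correspondences over $k$. Its realizations are the images of $1\in E$.
\end{defn}

We fix such a motive and spread it out over $\cO_k[1/N]$. We take $N$ divisible by $2$, by the discriminant of $k$ and by all primes up to $\dim X+w+2$. We also require that $S$ and $f$ be smooth and projective, that the Hodge sheaves be locally free, and that the Hodge--de Rham spectral sequence degenerate. Finally, $\cO_E$ should preserve the de Rham cohomology and the sheaves $R^wf_*\Z_p$, and the latter should be torsion free, for $p\nmid N$. Write $H$ for the de Rham realization, $r$ for its rank, and $\LL_p$ for the $p$-adic realization. Then $H=\bigoplus H_\sigma$, where $\sigma$ runs over the embeddings $E\to k$.

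\begin{defn}[\cite{MW}]
Let $Y$ be an $\F_p$-scheme with absolute Frobenius $F$. An $F$-zip on $Y$ is a vector bundle $V$ with a descending filtration $C$ and an ascending filtration $D$ by subbundles, and a graded isomorphism $F^*\gr_CV\cong\gr^DV$. A unit $F$-module is a vector bundle $V$ with an isomorphism $F^*V\cong V$.
\end{defn}

Let $p\nmid N$, and let $\p$ and $\lambda$ be primes of $k$ and $E$ above $p$. The Hodge filtration, the conjugate filtration and the inverse Cartier operator make $H^w_{\rm dR}(X_\p/S_\p)$ an $F$-zip. Put
\[
H_{\lambda,\p}=\bigoplus_{\sigma^{-1}\p=\lambda}H_\sigma/\p,\qquad \LL/\lambda=\LL_p/\lambda\LL_p .
\]
The first is a direct factor of this $F$-zip (see the proof of Theorem~\ref{padic}). We regard the second as an $\F_p$-local system. Let $s_j(V)$ be the sum of the $j$-th powers of the Chern roots of $V$, and define integers
\[
h(\sigma)=\int_S\sum_i i\,s_{n-1}(\gr^iH_\sigma),\qquad
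h_\lambda(\p)=\sum_{\sigma^{-1}\p=\lambda}h(\sigma).
\]

\begin{lem}\label{parity}
For every complex conjugation $c\in G$ we have $h_\lambda(c\p)=(-1)^nh_\lambda(\p)$.
\end{lem}
\begin{proof}
Embed $k$ in $\mathbb C$ so that conjugation induces $c$. By Hodge symmetry, the smooth bundle $\gr^{w-i}H_{c\sigma}$ is conjugate to $\gr^iH_\sigma$. Hence
\[
h(c\sigma)=(-1)^{n-1}\int_S\sum_i(w-i)s_{n-1}(\gr^iH_\sigma).
\]
Since $H_\sigma$ is flat, $\int_S s_{n-1}(H_\sigma)=0$. Thus $h(c\sigma)=(-1)^nh(\sigma)$.
\end{proof}

We now state what we need from $p$-adic Hodge theory. Let $K$ be the completion of $k_\p(p^{1/p^\infty})$, let $p^\flat\in K^\flat$ be the corresponding system of roots, and put $\xi=p-[p^\flat]$. We write $\mathbb W$ for Witt vectors and $\phi$ for their Frobenius.

\begin{thm}[Faltings, Imai--Kato--Youcis]\label{padic}
Let $R$ be a $p$-torsion free perfectoid $\cO_K$-algebra with an $\cO_k$-morphism $\Spec R\to S$, and put $R_0=(R/p)_{\rm red}$. There is a finite projective $\mathbb W(R^\flat)$-module $\fM$ with a map $\varphi:\phi^*\fM\to\fM$, compatible with base change in $R$, with the following properties.

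(i). There is a decomposition $\phi^*\fM=\bigoplus_iP_i$ such that the maps $\xi^{-i}\varphi|_{P_i}$ give an isomorphism $\bigoplus_iP_i\to\fM$.

(ii). Under tilting, the unit $F$-module $(\fM/p)[1/p^\flat]$ corresponds to $\LL/\lambda$, naturally in $R$.

(iii). The module $\phi^*(\fM\otimes\mathbb W(R_0))$, with the Frobenius $\Phi=\phi^*\varphi$, is naturally the $\lambda$-part of the crystalline cohomology of $X_{R_0}$. Its reduction modulo $p$ is $H_{\lambda,\p}\otimes R_0$. On this reduction, $F^*C^i$ is the image of $\Phi^{-1}(p^i)$, and the isomorphisms of the $F$-zip are induced by $p^{-i}\Phi$.
\end{thm}
\begin{proof}
By \cite{Fa}, Theorem 6.2, the relative de Rham cohomology is a Fontaine--Laffaille module on the $\p$-adic completion of $S$. Its associated local system, in the covariant normalization, is $R^wf_*\Z_p$. The functor to local systems is fully faithful, so $\cO_E$ acts on this module. This action is the de Rham action of the correspondences: both are horizontal, and they agree on fibres because the comparison theorem respects cycle classes, products and duality. So we may pass to $\lambda$-parts.

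By the first theorem in the introduction of \cite{IKY}, a Fontaine--Laffaille module with weights in $[0,p-2]$ is the crystalline realization of a locally filtered free prismatic $F$-crystal, which has the same \'etale realization. Let $\fM$ be its value on the prism $(\mathbb W(R^\flat),\xi)$. Being locally filtered free means that the Rees module of the Nygaard filtration on $\phi^*\fM$ is finite projective. Lifting the graded pieces of its reduction from $R$ to the $\xi$-complete ring $\mathbb W(R^\flat)$ gives (i). Statement (ii) and the first part of (iii) are the definitions of the two realizations. The rest of (iii) is Mazur's theorem (cf. \cite{BO}, \S8).
\end{proof}

\section{Chern--Simons classes of $F$-zips}
Let $\ell$ be an odd prime, let $m$ be a power of $\ell$ dividing $p-1$, and put $\Lambda=\Z/m\Z$. Fix a surjection $\log:\F_p^\times\to\Lambda$. We identify $\mu_m$ with $\Lambda$ over $\F_p$ by $a^{(p-1)/m}\mapsto\log a$, and we lift this identification to $\Z_p$. Tate twists can then be omitted over these bases. We write $\kappa(a)\in H^1(Y,\Lambda)$ for the Kummer class of a unit $a$. More generally, if $L$ is a line bundle, $m\mid j$, and $a$ trivializes $L^j$, then $\kappa(a)$ is the class of the torsor of $m$-th roots of $a$ in $L^{j/m}$.

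For a scheme or algebraic stack $Y$ over $\F_p$, let
\[
\mathcal K(Y)=\Omega^\infty\big(R\Gamma(Y,\Lambda)[2n]\big)
\]
be the space of \'etale cocycles of degree $2n$. Its set of components is $H^{2n}(Y,\Lambda)$, and a loop in it has a class in $H^{2n-1}(Y,\Lambda)$. Choose a point $\s\in\mathcal K(B\GL_j)$ representing $s_n$. A vector bundle $V$ of rank $j$ gives a point $\s(V)\in\mathcal K(Y)$. We use three kinds of paths, all compatible with pull-back.

(a). An isomorphism $V\to V'$ gives a path from $\s(V)$ to $\s(V')$.

(b). The endomorphism of the \'etale topos of a scheme induced by $F$ is canonically isomorphic to the identity. This gives a path from $\s(V)$ to $\s(F^*V)$. For stacks one takes the limit over schemes mapping to $Y$.

(c). A filtration of $V$ by subbundles gives a path from $\s(V)$ to $\s(\gr V)$. Indeed, let $P$ be the corresponding parabolic subgroup and $J$ its standard Levi subgroup. The map $BJ\to BP$ is an isomorphism on cohomology. So on $BP$ there is a unique homotopy class of such paths which is constant on $BJ$.

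\begin{defn}\label{cs}
The Chern--Simons class $\cs_n(V)\in H^{2n-1}(Y,\Lambda)$ of an $F$-zip is the class of the loop
\[
\s(V)\xrightarrow{(c)}\s(\gr_CV)\xrightarrow{(b)}\s(F^*\gr_CV)\xrightarrow{(a)}\s(\gr^DV)\xleftarrow{(c)}\s(V).
\]
A unit $F$-module is regarded as an $F$-zip with trivial filtrations.
\end{defn}

A path between two choices of $\s$ gives a homotopy between the resulting loops, so the class does not depend on $\s$. The same constructions apply to $c_1$. We orient loops so that, for $c_1$, the automorphism $a$ of a line bundle gives $\kappa(a)$.

\begin{lem}\label{split}
Let $V=\bigoplus_\nu L_\nu$ be a sum of line bundles.

(i). The loop defined by an automorphism $\bigoplus a_\nu$ has class $n\sum_\nu\kappa(a_\nu)c_1(L_\nu)^{n-1}$.

(ii). If each $L_\nu$ is a unit $F$-module, with structure map $\varphi_\nu\in\Gamma(L_\nu^{1-p})$, then $\cs_n(V)=n\sum_\nu\kappa(\varphi_\nu)c_1(L_\nu)^{n-1}$.
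\end{lem}
\begin{proof}
The paths (a) and (b) are natural in the constant coefficient space. Apply this to the map $K(\Lambda,2)^j\to K(\Lambda,2n)$ representing $\sum t_\nu^n$. A loop is a class on $Y\times S^1$, and taking the $S^1$-component is a derivation. So it suffices to treat $c_1$ of one line bundle. Then (i) is our convention.

Unit $F$-modules of rank one are classified by the stack $B\F_p^\times$ over $\F_p$. Its first cohomology is $\Hom(\F_p^\times\times\widehat\Z,\Lambda)$, which is detected on $\F_p$-points. At such a point the line bundle is trivial and the path (b) is constant. Hence (ii) follows from (i).
\end{proof}

The functor $\mathbb V\mapsto\mathbb V\otimes\cO$ identifies $\F_p$-local systems with unit $F$-modules. Fix a generator $\varepsilon$ of $H^1(\F_p,\Lambda)$. By the K\"unneth formula for $\GL_j(\F_p)\times\widehat\Z$, there are unique classes $x\in H^{2n-1}(\GL_j(\F_p),\Lambda)$ and $y\in H^{2n-2}(\GL_j(\F_p),\Lambda)$ such that, universally,
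\begin{equation}\label{xy}
\cs_n(\mathbb V\otimes\cO)=x(\mathbb V)+\varepsilon\cup y(\mathbb V).
\end{equation}
As they are classes of a finite group, $x$ and $y$ can be evaluated on local systems in any characteristic.

\begin{lem}\label{yzero}
If $\ell>j$ then $y=0$.
\end{lem}
\begin{proof}
The index of the diagonal subgroup of $\GL_j(\F_p)$ is congruent to $j!$ modulo $\ell$, so we may restrict to this subgroup. There $\kappa(\varphi_\nu)$ is a generator of the first cohomology of the $\nu$-th factor $\F_p^\times$, and has no $\varepsilon$-component. The $\varepsilon$-component of $c_1(L_\nu)$ is thus a multiple of $\varepsilon\cup\kappa(\varphi_\nu)$. Since $\kappa(\varphi_\nu)^2=0$, the claim follows from Lemma~\ref{split} (ii).
\end{proof}

If $\ell\nmid[\F_q:\F_p]$, then $\F_p^\times/m\cong\F_q^\times/m$, and we extend $\log$ to $\F_q^\times$ by this isomorphism.

\begin{defn}
Suppose that $\ell\nmid|G|$. We define $\cs_\lambda(\p)\in\Lambda$ as the image of $\cs_n(H_{\lambda,\p})$ under
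\[
H^{2n-1}(S_\p,\Lambda(n))\xrightarrow{\ \int\ }H^1(\cO_k/\p,\mu_m)=(\cO_k/\p)^\times/m\xrightarrow{\ \log\ }\Lambda .
\]
\end{defn}

\section{Arithmetic preliminaries}

\subsection{The tame $\cL$-invariant}
The group $K_{2n-2}(\cO_k)$ is finite. For odd $\ell$ and any integer $N'\geq 1$, there is a $G$-equivariant isomorphism
\begin{equation}\label{QL}
K_{2n-2}(\cO_k[1/N'])\otimes\Z_\ell\cong H^2(\cO_k[1/N'\ell],\Z_\ell(n)).
\end{equation}
For these facts see \cite{We}, Chapter VI.

\begin{defn}\label{adm}
A prime $\ell$ is admissible if $\ell>\max(n+1,r,|G|)$ and $\ell$ does not divide
\[
N\cdot\#K_{2n-2}(\cO_k)\cdot\prod_{v\mid N}({\rm N}v^{n-1}-1)({\rm N}v^n-1).
\]
\end{defn}

In this section $\ell$ is admissible, $p\nmid N$ is congruent to $1$ modulo $\ell$, and $m$ is the full $\ell$-part of $p-1$. Let $\cP$ be the set of primes of $k$ above $p$. For $\p\in\cP$ and any $i$ we have
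\[
H^1(k_\p,\Lambda(i))=k_\p^\times/m\xrightarrow{\ (\ord,\log)\ }\Lambda\oplus\Lambda,
\]
where $\log p=0$. This is an isomorphism, and these isomorphisms are compatible with $G$. Let $\Sel\subset H^1(k,\Lambda(1-n))$ consist of the classes which are unramified outside $p\ell$ and trivial at the places above $\ell$. Let $\Lambda^\cP_n$ be the module of functions $a:\cP\to\Lambda$ such that $a(c\p)=(-1)^na(\p)$ for all complex conjugations $c$.

Put $\cO=\Z_\ell[\mu_{|G|}]$. Since $\ell\nmid|G|$, we can decompose along the irreducible representations $\rho$ of $G$, realized on $\cO$-lattices $W$. We say that $\rho$ has parity $n$ if $\rho(c)=(-1)^n$ for all complex conjugations $c$.

\begin{prop}\label{selmer}
The map $\ord:\Sel\to\Lambda^\cP$ is injective, and its image contains $\Lambda^\cP_n$.
\end{prop}
\begin{proof}
Put $Y=\Spec\Z[1/N\ell]$. By localization in $K$-theory and admissibility, the group \eqref{QL} vanishes for $N'=N$. Hence $H^2(Y,W/m(n))=0$. Inertia at $\ell$ acts trivially on $W$, and $0<n<\ell-1$, so $H^0(Y,W/m(n))=0$ as well. If $\rho$ has parity $n$, complex conjugation acts trivially on $W(n)$. Tate's Euler characteristic formula then gives
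\begin{equation}\label{acyclic}
R\Gamma(Y,W/m(n))=0 .
\end{equation}

Let $V=W^\vee/m(1-n)$. By admissibility and local duality, $V$ has no local cohomology at the primes dividing $N$, and $H^0(\Q_\ell,V)=0$. Thus $\Hom_G(W,\cO\otimes\Sel)$ is the first cohomology of $V$ on $Y\setminus\{p\}$ with compact support at $N\ell$. Localization at $p$ gives an exact sequence
\[
H^1_c(Y,V)\to\Hom_G(W,\cO\otimes\Sel)\xrightarrow{\ \ord\ }\Hom_G(W,\cO\otimes\Lambda^\cP)\to H^2_c(Y,V).
\]
By Artin--Verdier duality (cf. \cite{Mi}, II.3), the outer terms are dual to $H^2(Y,W/m(n))$ and $H^1(Y,W/m(n))$. The first always vanishes, and the second vanishes if $\rho$ has parity $n$.
\end{proof}

\begin{defn}\label{Linv}
The tame $\cL$-invariant is the $G$-equivariant endomorphism $\cL=\log\circ\ord^{-1}$ of $\Lambda^\cP_n$. It depends only on $k$, $n$, $p$ and $\log$. For $\rho$ of parity $n$, let $\cL_\rho$ be the induced endomorphism of $\Hom_G(W,\cO\otimes\Lambda^\cP)$.
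\end{defn}

\subsection{Derivatives of Artin $L$-functions}
Let $\Delta=\F_p^\times/m$ and $\cR=\cO[\Delta]$. Put $T=[\delta]-1$, where $\log\delta=1$. Let $\psi:{\rm Gal}(\overline\Q/\Q)\to\Delta$ be given by the action on $\mu_p$, and let the Galois group act on $\cR$ by multiplication by $[\psi]$. We fix embeddings of $\overline\Q$ in $\mathbb C$ and $\overline\Q_\ell$, and form Artin $L$-functions with arithmetic Frobenius elements. For $\rho$ of parity $n$, define $\theta_\rho\in\cR[1/\ell]$ by requiring
\[
\chi(\theta_\rho)=L^{(p)}(\rho\otimes\chi\psi,1-n)
\]
for all characters $\chi$ of $\Delta$. The superscript means that the Euler factor at $p$ is omitted. For the trivial representation and even $n$,
\begin{equation}\label{theta1}
\theta_1=-\frac{p^{n-1}}n\sum_{a=1}^{p-1}B_n(a/p)\,[a].
\end{equation}

\begin{thm}[Johnston--Nickel]\label{etnc}
Suppose that the complex $R\Gamma(\Z[1/Np\ell],W\otimes_\cO\cR(n))$ is represented by a square matrix $A$ over $\cR$, placed in degrees $1$ and $2$. Then $\theta_\rho=\nu\det A$ for some $\nu\in\cR^\times$.
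\end{thm}
\begin{proof}
The field cut out by $\rho$ is totally real or CM. Its compositum with $\Q(\mu_p)$ is a Galois CM field whose group has an abelian Sylow $\ell$-subgroup. For such a field, \cite{JN}, Theorem 1.2 proves the $\ell$-part of sign $(-1)^n$ of the equivariant Tamagawa number conjecture at $1-n$. Our statement is its $\rho$-component, written in the dual form. The conjecture omits the Euler factors at $N\ell$, but these are units of $\cR$ by admissibility.
\end{proof}

\begin{prop}\label{leading}
Let $\rho$ have parity $n$, let $\Fr$ be a Frobenius element at $p$, and let $t$ be the rank of $W_0=W^{\Fr=1}$. Then $L(\rho,1-n)$ is a unit of $\cO$, and
\[
\theta_\rho\equiv L(\rho,1-n)\,\det(1-\Fr\mid W/W_0)\,\det(\cL_\rho)\,T^t\pmod{(m,T^{t+1})}.
\]
\end{prop}

Since $t<\ell$, we have $\cR/(m,T^{t+1})=(\cO/m)[T]/T^{t+1}$. So this congruence determines $\det\cL_\rho$.

\begin{proof}
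Write $\mathsf H^i=H^i(\Z[1/Np\ell],W/m(n))$. By \eqref{acyclic} and localization at $p$, these groups vanish for $i\neq1,2$, and the maps
\[
\ord:\mathsf H^1\to W_0/m,\qquad \inv_p:\mathsf H^2\to W_0/m
\]
are isomorphisms. Let $\cL'=\log\circ\ord^{-1}$, an endomorphism of $W_0/m$. Pair $z\in\mathsf H^1$ with $c\in\Hom_G(W,\cO\otimes\Sel)$. The local invariants of $z\cup c$ vanish away from $p$. By reciprocity the invariant at $p$, which is a tame symbol, vanishes too:
\[
\langle\ord z,\log c\rangle=\langle\log z,\ord c\rangle .
\]
Thus $\cL_\rho$ is the transpose of $\cL'$.

Let $\mathfrak a=(m,T)$. Then $\cR/\mathfrak a=\cO/m$, and $\mathfrak a/\mathfrak a^2$ is free over $\cO/m$ with basis $m,T$. The complex in Theorem~\ref{etnc} is perfect, and its reduction modulo $\mathfrak a$ has cohomology $\mathsf H^i$. As $\cR$ is local, it is represented by a $t\times t$ matrix $A$ with entries in $\mathfrak a$. We choose the bases so that they correspond, under $\ord$ and $\inv_p$, to one and the same basis of $W_0/m$. Then $A$ modulo $\mathfrak a^2$ is the connecting map $\mathsf H^1\to\mathsf H^2\otimes\mathfrak a/\mathfrak a^2$.

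This map can be computed over $\Q_p$, where only $W_0$ contributes. There $W_0\otimes\cR(n)$ is the twist of a constant module tensored with $\Z_\ell(1)$ by the character $\eta=\chi_{\rm cyc}^{n-1}[\psi]$, and $\eta\equiv1\pmod{\mathfrak a}$. Without the twist the connecting map is zero, because Kummer classes lift to $\Z_\ell(1)$. With the twist it is therefore the cup product with $\eta-1$. By local class field theory, it sends $z\in\Q_p^\times$ to $\pm(1-\eta({\rm rec}\,z))$, with a sign independent of $z$. For $b\in\Z_p^\times$ we have
\[
\eta\big({\rm rec}(p^ab)\big)=p^{(n-1)a}[b]^{-1}.
\]
Replacing $A$ by $-A$ if necessary, we get
\begin{equation}\label{matrix}
A\equiv(1-p^{n-1})\,{\rm Id}+T\cL'\pmod{\mathfrak a^2}.
\end{equation}

Now write $\theta_\rho=\nu\det A$. The $\ell$-part of $1-p^{n-1}$ is exactly $m$. So at $T=0$, \eqref{matrix} gives $\det A\in(1-p^{n-1})^t(1+m\cO)$. On the other hand,
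\[
\theta_\rho|_{T=0}=L(\rho,1-n)\det(1-p^{n-1}\Fr\mid W).
\]
It follows that the unit $\nu$ is congruent to $L(\rho,1-n)\det(1-\Fr\mid W/W_0)$ modulo $\mathfrak a$. Finally, \eqref{matrix} gives $\det A\equiv\det(\cL')T^t$ modulo $(m,T^{t+1})$.
\end{proof}

\section{Specialization theorem}
In this section $\ell$ is any odd prime, $p\nmid N$, and $m$ is any power of $\ell$ dividing $p-1$. We regard classes on $S_\p$ as classes on $S_K$ through
\[
H^*(S_\p,\Lambda)\cong H^*(S_{\cO_K},\Lambda)\to H^*(S_K,\Lambda).
\]

\begin{thm}[Specialization]\label{spec}
In $H^{2n-1}(S_K,\Lambda)$ we have
\[
x(\LL/\lambda)+\varepsilon\cup y(\LL/\lambda)
=\cs_n(H_{\lambda,\p})+n\,\kappa(p)\cup\sum_i i\,s_{n-1}(\gr^iH_{\lambda,\p}).
\]
\end{thm}

We first prove a universal form of this identity in equal characteristic. Let $w_1,\dots,w_j$ be the Hodge weights of $H_{\lambda,\p}$, with multiplicities, and let $\mathbb A^1=\Spec\F_p[u]$. Let $\mathcal G$ be the scheme over $\mathbb A^1$ of pairs $(g,g')\in\GL_j\times\GL_j$ such that
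\[
g_{ab}=u^{w_a-w_b}g'_{ab}\ \text{ if }w_a\geq w_b,\qquad
g'_{ab}=u^{w_b-w_a}g_{ab}\ \text{ if }w_a\leq w_b .
\]
It is open in an affine space over $\mathbb A^1$, hence smooth. It is the flat closure of the group defined for $u\neq0$ by $gu^\mu=u^\mu g'$, where $u^\mu={\rm diag}(u^{w_a})$. So it is a group scheme. It contains $J\times\mathbb A^1$ diagonally, where $J$ is the centralizer of $u^\mu$. Its fibre at $0$ is the fibre product over $J$ of two opposite parabolic subgroups, an extension of $J$ by a connected unipotent group.

The matrices $g$ and $g'$ define vector bundles $M$ and $M'$ on the classifying stack $B\mathcal G$. Where $u\neq0$ we have an isomorphism $u^\mu:M'\to M$. Where $u=0$, the bundle $M'$ has a descending filtration, $M$ has an ascending filtration, and $\gr M'=\gr M$.

\begin{defn}
Let $\fS$ be the stack over $B\mathcal G$ of isomorphisms $F^*M\cong M'$.
\end{defn}

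This stack is smooth over $\mathbb A^1$. Where $u\neq0$, the bundle $M$ is a unit $F$-module. Where $u=0$, the bundle $M'$ is an $F$-zip, whose ascending filtration is the pull-back by $F$ of the filtration of $M$.

For a stack $Y$ over $\mathbb A^1$, let $\iota:Y_0\to Y$ be the fibre at $0$ and let $\jmath:Y_\eta\to Y$ be its complement. Put
\[
\Psi(Y)=R\Gamma(Y_0,\iota^*R\jmath_*\Lambda).
\]
This complex is contravariant in $Y$. It receives maps from $R\Gamma(Y_0,\Lambda)$ and from $R\Gamma(Y_\eta,\Lambda)$, which agree on $R\Gamma(Y,\Lambda)$. If $Y$ is smooth over $\mathbb A^1$, purity gives
\begin{equation}\label{purity}
H^i\Psi(Y)=H^i(Y_0,\Lambda)\oplus\kappa(u)\cup H^{i-1}(Y_0,\Lambda).
\end{equation}

\begin{lem}\label{universal}
In $H^{2n-1}\Psi(\fS)$ we have
\[
\cs_n(M|_{\fS_\eta})=\cs_n(M'|_{\fS_0})+n\,\kappa(u)\cup\sum_i i\,s_{n-1}(\gr^iM').
\]
\end{lem}
\begin{proof}
There are two paths from $\s(M')$ to $\s(M)$ in $\Omega^\infty(\Psi(B\mathcal G)[2n])$. The path $\beta$ comes from the isomorphism $u^\mu$ where $u\neq 0$. The path
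\[
\alpha:\quad\s(M')\to\s(\gr M')=\s(\gr M)\leftarrow\s(M)
\]
comes from the filtrations where $u=0$. Their difference is a class $\beta-\alpha\in H^{2n-1}\Psi(B\mathcal G)$.

By \eqref{purity} and the description of the special fibre of $\mathcal G$, restriction to $BJ\times\mathbb A^1$ is an isomorphism on $H^*\Psi$. On that stack $M=M'=\bigoplus V_i$, the path $\alpha$ is constant, and $\beta$ is the loop of the automorphism $\bigoplus u^i$. The splitting principle and Lemma~\ref{split} (i) give
\[
\beta-\alpha=n\,\kappa(u)\cup\sum_i i\,s_{n-1}(\gr^iM').
\]

On $\fS$ we also have the Frobenius path $\gamma$ from $\s(M)$ to $\s(F^*M)=\s(M')$. By definition, $\gamma$ followed by $\beta$ has class $\cs_n(M|_{\fS_\eta})$. On $\fS_0$, apply the homotopy (b) to the path $\s(M)\to\s(\gr M)$. It shows that the two composites
\[
\s(\gr M)\to\s(F^*\gr M)\leftarrow\s(F^*M),\qquad
\s(\gr M)\leftarrow\s(M)\to\s(F^*M)
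\]
are homotopic. Substituting this in Definition~\ref{cs}, we see that $\alpha$ followed by $\gamma$ has class $\cs_n(M'|_{\fS_0})$. The two Chern--Simons classes therefore differ by $\beta-\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spec}]
Let $\mathcal U$ be the category of affinoid perfectoid objects $U={\rm Spa}(R[1/p],R)$ of the pro-\'etale site of the adic space of $S_K$ which lie over an affine open of the formal model. They form a basis of this site (cf. \cite{Sc}, \S4). Since $S$ is proper, and tilting preserves \'etale sites,
\[
R\Gamma(S_K,\Lambda)=R\lim_{\mathcal U}R\Gamma(U_{\text{\'et}},\Lambda)
=R\lim_{\mathcal U}R\Gamma(U^\flat_{\text{\'et}},\Lambda).
\]

Make $R^\flat$ an $\F_p[u]$-algebra by $u\mapsto-p^\flat$, the reduction of $\xi$. This element is not a zero divisor. Put $M=\fM/p$ and $M'=F^*M$. By Theorem~\ref{padic} (i), the map $\varphi:M'\to M$ has matrix $u^\mu$ in suitable local bases. Two such pairs of bases differ by a unique point of $\mathcal G$. We obtain a morphism $\Spec R^\flat\to\fS$, natural in $U$.

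The ring $R^\flat$ is $u$-adically complete. By Gabber's affine base change theorem \cite{Ga}, $\Psi(\Spec R^\flat)=R\Gamma(\Spec R^\flat[1/u],\Lambda)$. This maps to $R\Gamma(U^\flat_{\text{\'et}},\Lambda)$. Passing to the limit, we get a map
\[
\Psi(\fS)\longrightarrow R\Gamma(S_K,\Lambda)
\]
which respects products. We compute the images of the terms in Lemma~\ref{universal}.

By Theorem~\ref{padic} (ii) and \eqref{xy}, the left side maps to $x(\LL/\lambda)+\varepsilon\cup y(\LL/\lambda)$. The class $\kappa(u)$ maps to $\kappa(p)$, because $(p^\flat)^\sharp=p$ and $m$ is odd. The remaining classes are pulled back to $\fS_0$ from the stack of $F$-zips. The ring $R^\flat/u=R/p$ has the same \'etale site as $R_0$. By Theorem~\ref{padic} (iii), the $F$-zip $M'\otimes R_0$ is the pull-back of $H_{\lambda,\p}$, naturally in $U$. Tilting is compatible with the specialization maps from $U$ and $U^\flat$ to $\Spec R_0$. So these classes map to the corresponding classes of $H_{\lambda,\p}$, pulled back from $S_\p$.
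\end{proof}

\section{Maillot--R\"ossler formula at finite places}
With $\ell$, $p$ and $m$ as in Section~5, the trace map of $S$ defines a global class
\[
c_\lambda=\int_S x(\LL/\lambda)\in H^1(k,\Lambda(1-n)).
\]
We say that $f$ has good reduction above $\ell$ if $S$ and $f$ have smooth projective models at every place of $k$ above $\ell$.

\begin{lem}\label{global}
(i). The class $c_\lambda$ is unramified outside $Np\ell$.

(ii). If $f$ has good reduction above $\ell$, then $c_\lambda$ is trivial at all $v\mid\ell$.

(iii). For $\p\mid p$ we have $\ord_\p c_\lambda=n\,h_\lambda(\p)$. If $\ell>\max(r,|G|)$, then also $\log_\p c_\lambda=\cs_\lambda(\p)$.
\end{lem}
\begin{proof}
The local system and the trace map extend over $\cO_k[1/Np\ell]$, which gives (i).

Let $v\mid\ell$. The local system extends to the model of $S$ over $\cO_v$. By proper base change, $H^{2n-1}$ of this model with coefficients in $\Lambda$ equals that of its special fibre. The latter is a proper variety of dimension $n-1$ over a finite field of characteristic $\ell$. Its $\ell$-cohomological dimension is at most $n$, by Artin--Schreier theory. Since $n<2n-1$, the class $x(\LL/\lambda)$ vanishes on $S_{k_v}$. This gives (ii).

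For (iii), apply the trace map to Theorem~\ref{spec}. The restriction $H^1(k_\p,\Lambda)\to H^1(K,\Lambda)$ is injective, since $K$ is the completion of a union of extensions of $p$-power degree. Hence over $k_\p$ we have
\[
c_\lambda=n\,h_\lambda(\p)\,\kappa(p)+\int_{S_\p}\cs_n(H_{\lambda,\p})-\varepsilon\int_Sy(\LL/\lambda).
\]
The last two terms are unramified, and the last one vanishes if $\ell>r$ by Lemma~\ref{yzero}.
\end{proof}

\begin{thm}[Tame Maillot--R\"ossler formula]\label{main}
Consider any motive over $S$ with coefficients in $E$. Let $\ell$ be admissible, let $p\nmid N$ be a prime congruent to $1$ modulo $\ell$, and let $m$ be the $\ell$-part of $p-1$. Then for every prime $\lambda\mid p$ of $E$,
\[
\cs_\lambda=n\,\cL(h_\lambda)\qquad\text{in }\Lambda^\cP .
\]
For every irreducible representation $\rho$ of $G$ of parity $n$,
\[
\det\cL_\rho=\frac{\theta_\rho^{[t]}}{L(\rho,1-n)\,\det(1-\Fr\mid W/W_0)},
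\]
where $t$ is the rank of $W_0=W^{\Fr=1}$ and $\theta_\rho^{[t]}$ is the coefficient of $T^t$ in $\theta_\rho$ modulo $m$.
\end{thm}
\begin{proof}
By admissibility, $H^1(k_v,\Lambda(1-n))=0$ for $v\mid N$. So $c_\lambda\in\Sel$ by Lemma~\ref{global} (i) and (ii). By Lemma~\ref{global} (iii) and Lemma~\ref{parity}, $\ord c_\lambda=n\,h_\lambda$ lies in $\Lambda_n^\cP$. Proposition~\ref{selmer} and Definition~\ref{Linv} now give
\[
\cs_\lambda=\log c_\lambda=\cL(\ord c_\lambda)=n\,\cL(h_\lambda).
\]
The second formula is Proposition~\ref{leading}.
\end{proof}

When $t=1$, the theorem has the same form as the conjecture recalled in the introduction.

\begin{cor}\label{first}
(i). Let $\rho$ have parity $n$ and character $\chi$, and suppose that $t=1$. Then for $\p\in\cP$,
\[
\sum_{\gamma\in G}\chi(\gamma)\cs_\lambda(\gamma\p)
=\frac{n\,\theta^{[1]}_\rho}{L(\rho,1-n)\det(1-\Fr\mid W/W_0)}\sum_{\gamma\in G}\chi(\gamma)h_\lambda(\gamma\p).
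\]

(ii). Suppose that $n$ is even and that $h(\sigma)$ does not depend on $\sigma$, for instance that $E=\Q$. Then for every $\p\in\cP$,
\[
\cs_\lambda(\p)=\frac{n\,h_\lambda(\p)}{B_n}\sum_{a=1}^{p-1}B_n(a)\log a .
\]
\end{cor}
\begin{proof}
In (i), $\cL$ acts on the $\rho$-isotypic part by the scalar $\cL_\rho$, and we project to that part. In (ii) the function $h_\lambda$ is constant, so only the trivial representation occurs. We use \eqref{theta1}, the equality $\zeta(1-n)=-B_n/n$, and $p\equiv1\pmod m$.
\end{proof}

Let $\mathsf M_p=\prod_{a=1}^{(p-1)/2}a^a$ be Merel's number. The substitutions $a\mapsto p-a$ and $a\mapsto2a\bmod p$ give, in $\Lambda$,
\[
\sum_{a=1}^{p-1}\log a=\sum_{a=1}^{p-1}a\log a=0,\qquad 3\sum_{a=1}^{p-1}a^2\log a=-4\log\mathsf M_p .
\]
So for $n=2$, Corollary~\ref{first} (ii) reads $\cs_\lambda(\p)=-16\,h_\lambda(\p)\log\mathsf M_p$.

We make this explicit in rank two. Let $S$ be a curve and let $p$ split completely in $k$. Suppose that $H_{\lambda,\p}$ has rank two and weights $0,1$, and that its determinant is the $F$-zip $H^2_{\rm dR}(\mathbb P^1)$. Let $\omega=C^1$. The Hasse invariant $\Ha\in\Gamma(\omega^{p-1})$ is the map $\omega\to\gr^D_1\cong\omega^p$. We assume that its zeros are isolated. At each of them, $\omega=D_0\cong\omega^{-p}$, which gives a generator $b$ of $\omega^{p+1}$. At any other closed point $z$, the norm of $\Ha(z)$ is a well defined element $a_z\in\F_p^\times$, the reduction of the unit root of Frobenius.

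\begin{cor}\label{ranktwo}
Suppose in addition that $h(\sigma)$ does not depend on $\sigma$. Let $B$ be a rational section of $\omega^{p+1}$, nonzero on each component of $S_\p$, which is regular and equal to $b$ at every zero of $\Ha$. Then
\[
\prod_za_z^{\ord_zB}=\mathsf M_p^{\,8\deg\omega}\qquad\text{in }\F_p^\times/m .
\]
\end{cor}

This applies, for instance, to generically ordinary families of abelian surfaces with quaternionic multiplication.

\begin{proof}
The stack $\mathcal Z$ of such $F$-zips is the quotient of ${\rm SL}_2$ by an extension of $\mathbb G_m$ by a connected unipotent group. By the Leray spectral sequence, $H^3(\mathcal Z,\Lambda)$ has order at most $m^2$.

The pair $(\omega^{p+1},b)$ has a first Chern class relative to the locus $\Ha=0$. Its product with $\kappa(\Ha)$ defines a class $\tau\in H^3(\mathcal Z,\Lambda)$. Restrict to the stack $B\F_p^\times$ of split $F$-zips $\omega\oplus\omega^{-1}$. There $\tau=2\kappa(\Ha)c_1(\omega)$ and $\varepsilon\cup c_1(\omega)$ form a basis of $H^3\cong\Lambda^2$. So restriction is bijective on $H^3$. By Lemma~\ref{split} (ii), $\cs_2$ restricts to $-4\kappa(\Ha)c_1(\omega)$. Therefore $\cs_2=-2\tau$ on $\mathcal Z$.

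On $S_\p$ the relative Chern class is the class of the divisor of $B$. Thus $\cs_\lambda(\p)=-2\sum_z\ord_z(B)\log a_z$. It remains to note that $h_\lambda(\p)=\deg\omega$.
\end{proof}

The primes dividing $\#K_{2n-2}(\cO_k)$ were excluded in Definition~\ref{adm}. At these primes, the existence of $c_\lambda$ puts a constraint on the Chern numbers themselves.

\begin{thm}[Stickelberger relation]\label{stick}
Consider any motive over $S$ with coefficients in $E$. Let $\ell\nmid 2n$ be a prime above which $f$ has good reduction. Then
\[
\vartheta=\sum_{\gamma\in G}h(\gamma|_E)\,\gamma^{-1}\in\Z[G]
\]
annihilates $K_{2n-2}(\cO_k)\otimes\Z_\ell$.
\end{thm}
\begin{proof}
By \eqref{QL}, this finite group is a quotient of $H^1(\cO_k[1/\ell],\Q_\ell/\Z_\ell(n))$. We show that $\vartheta$ kills every element $z$ of the latter. For $v\nmid\ell$ the group $H^1(\cO_k/v,\Q_\ell/\Z_\ell(n))$ is zero. So for a large power $m$ of $\ell$, the element $z$ comes from a class $z_m\in H^1(\cO_k[1/\ell],\Lambda(n))$ which is trivial at the finitely many places $v\mid N$, $v\nmid\ell$.

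Let $p\nmid N$ split completely in $k(\mu_m)$, let $\p\mid p$, and put $\lambda=\p\cap E$. Then $h_\lambda(\gamma\p)=h(\gamma|_E)$. By Lemma~\ref{global} (i), (ii) and the choice of $z_m$, the local invariants of $c_\lambda\cup z_m$ vanish away from $p$. Above $p$ the class $z_m$ is unramified. Reciprocity and Lemma~\ref{global} (iii) give
\[
0=n\sum_{\gamma\in G}h(\gamma|_E)\,z_m(\Fr_{\gamma\p})=n\,(\vartheta z_m)(\Fr_\p).
\]
By the Chebotarev density theorem, $\vartheta z_m$ restricts to zero over $k(\mu_m)$. Hence $\vartheta z$ comes from $H^1({\rm Gal}(k(\mu_{\ell^\infty})/k),\Q_\ell/\Z_\ell(n))$. This group vanishes, because the Galois group is procyclic and acts nontrivially on the divisible group $\Q_\ell/\Z_\ell(n)$.
\end{proof}

For example, $691$ divides the order of $K_{22}(\Z)$. So if $f:X\to S$ is defined over $\Q$, has good reduction at $691$, and $\dim S=11$, then for each $w$ separately
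\[
\int_S\sum_i i\,s_{11}\big(R^{w-i}f_*\Omega^i_{X/S}\big)\equiv0\pmod{691}.
\]

\begin{rem}
(i). The classes $c_\lambda$ play the part of the Gauss sums in the classical proofs of annihilation theorems for $K$-groups (cf. \cite{CS,Ba}).

(ii). We have not treated families with singular fibres. The modular curve nevertheless gives a check on the signs; formulas of this kind for its supersingular points are proved in \cite{Le}. Take $p=11$, $m=5$, and logarithms to the base $2$, so that $\log\mathsf M_{11}=4$. As $\deg\omega=1/24$, the right side of Corollary~\ref{ranktwo} has logarithm $3$. On the left take for $B$ the Eisenstein series $E_{12}$, whose quotient by the discriminant is $j+4$ modulo $11$. The supersingular invariants are $j=0$ and $j=1$, with $6$ and $4$ automorphisms. Weil reciprocity then gives $\frac16\log4+\frac14\log5=3$ as well.
\end{rem}

\end{document}
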